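\documentclass{scrartcl}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage[english]{babel}
\usepackage[runin]{abstract}
\usepackage[numbers]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}
\newtheorem*{remark}{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\mesh}{\mathrm{mesh}}
\newcommand{\md}{\mathrm{mod}}
\newcommand{\inner}[2]{\langle #1 , #2 \rangle}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\C}{\mathbb{C}}
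\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator{\re}{Re}

\title{Modified Lagrangians and \\ Integrable Standard Maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\abslabeldelim{.}
\setlength{\abstitleskip}{-\absparindent}
\begin{abstract}
Suris determined the potentials for which the standard map has a first integral that is affine in the small parameter. For periodic potentials we remove this ansatz, as well as the restriction to one degree of freedom. We show that an analytic family of potentials starting at zero is integrable on some open set of rotation vectors, however small, if and only if it is a sum of Suris potentials in orthogonal directions. These are also the only families with an exactly conserved modified energy, and the only ones with a convergent modified equation. One step of the proof attaches a modified Lagrangian to every resonance.
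\end{abstract}

\section{Introduction}

The difference equation
\begin{equation}\label{std}
x_{j+1} - 2x_j + x_{j-1} = -\nabla V(x_j,\eps), \qquad V(x,0) = 0,
\end{equation}
with $V$ periodic in $x \in \R^N$, defines the standard map and describes the equilibria of the Frenkel-Kontorova model. For $\eps = h^2$ it is the St\"ormer-Verlet method with a potential that may depend on the step size. In 1989, \citet*{suris} found all potentials on the line for which it has a symmetric first integral of the form $\Phi_0 + \eps\Phi_1$. The periodic ones are given, up to scaling, by
\[ V'(x) = 2 \arg\!\left( 1 + a e^{ix} + b e^{2ix} \right). \]
They play the role that ellipses play for billiards. It is natural to ask whether the list becomes longer when no ansatz is made for the integral, or when $N > 1$. In this paper we show that it does not.

The closest earlier result is due to \citet*{ft}. They prove for $N=1$ that a potential which is $C^r$-close to a small Suris potential, and has a curve of periodic points for every rational rotation number in $[\frac16,\frac13]$, is a Suris potential. They point out that this leaves open whether integrals such as $\Phi_0 + \eps\Phi_1 + \eps^2\Phi_2$ lead to new potentials, for which some of those curves break up. \citet*{ams} exclude deformations that are linear in $\eps$. Rational maps were studied by \citet*{torgerson} and, for $N=2$, by \citet*{mclachlan}. \citet*{ann} give integrable examples with a convergent modified Hamiltonian. For the corresponding questions about billiards we refer to \cite{huang,koval,openai}.

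Our main result, Theorem \ref{thm-main}, states that the following are equivalent for a real analytic $V$: there is a torus of periodic orbits for every rational rotation vector in some open set; there are $N$ independent first integrals; there is one first integral close to the kinetic energy; the modified equation converges; $V$ is a sum of Suris potentials in orthogonal directions. This settles the question left open in \cite{ft}. Like the theorem of Suris, ours is about families. It therefore does not contain the result of \cite{ft}, which concerns individual potentials of finite smoothness.

One step of the proof uses the modified Lagrangian of \citet*{vermeeren}, which turns a discrete action into a first order continuous one by means of the Euler-Maclaurin formula and an elimination of higher derivatives. We apply it to the action of $m$ steps near a resonance of order $m$. Perturbation theory produces poles of unbounded order there, but the modified equation shows that in the slope of the invariant curves they add up to one simple pole. If there are finitely many resonances, the slope is then a rational function, and its symmetries determine the potential. Finiteness comes from a Galois argument. Cyclotomic fields were used before, in a linearized problem, by \citet*{koval}. The reduction to $N=1$ adapts an idea of \citet*{kt} from continuous time.

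Section \ref{sec-std} collects the notions of integrability and reduces them to a formal one. Section \ref{sec-modlag} contains a self-contained algebraic version of the modified Lagrangian. We treat one degree of freedom in Section \ref{sec-one} and the general case in Section \ref{sec-many}. Some examples follow in Section \ref{sec-ex}.

\section{Standard maps}\label{sec-std}

Let $\Lambda \subset \R^N$ be a lattice and let $\Lambda^*$ be the set of vectors $k$ with $\inner{k}{\Lambda} \subset 2\pi\Z$. Throughout, $V$ is a real analytic function on $(\R^N/\Lambda) \times (-\eps_0,\eps_0)$ that vanishes for $\eps = 0$ and has mean zero in $x$. We write
\[ V = \sum_{n \geq 1} \eps^n V_n(x) = \sum_{n \geq 1} \sum_{k \in \Lambda^*} \widehat V(n,k)\, \eps^n e^{i\inner{k}{x}} \]
and call the set $\Sigma$ of pairs $(n,k)$ with $\widehat V(n,k) \neq 0$ the \emph{support} of $V$. Equation \eqref{std} is the discrete Euler-Lagrange equation of
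\begin{equation}\label{Ldisc}
L(x,y) = \tfrac12 |y-x|^2 - V(x,\eps).
\end{equation}
The \emph{standard map} is $F: (x_0,x_1) \mapsto (x_1,x_2)$.

\subsection{Notions of integrability}

A \emph{first integral on} an open set $U \subset \R^N$ is a smooth function $\Phi(x,y,\eps)$, defined for $y - x \in U$ and small $\eps$, which is invariant under simultaneous translation of $x$ and $y$ by $\Lambda$ and satisfies $\Phi \circ F = \Phi$ where both sides are defined. A vector $\omega$ is \emph{rational} of order $m$ if $m$ is the least positive integer with $m\omega \in \Lambda$. We consider the following conditions, each for some nonempty open set $U$.
\begin{enumerate}[(A)]
\item For every rational $\omega \in U$ there are arbitrarily small $\eps \neq 0$ for which every $x_0 \in \R^N$ belongs to a solution of \eqref{std} with $x_{j+m} = x_j + m\omega$.
\item There are first integrals $\Phi = (\Phi^1,\ldots,\Phi^N)$ on $U$ with $\det \partial_y \Phi \neq 0$ at $\eps = 0$.
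\item There is a first integral on $U$ of the form $\frac12|y-x|^2 + \O(\eps)$.
\end{enumerate}

\begin{definition}
For $a,b \in \C$ with $|a|+|b|<1$, the \emph{Suris potential} $S_{a,b}$ is the $2\pi$-periodic function of mean zero with $S_{a,b}'(\theta) = 2\arg(1 + ae^{i\theta} + be^{2i\theta})$. We say that $V$ is \emph{of Suris type} if, for small $\eps$,
\[ V(x,\eps) = \sum_{j=1}^r \frac{1}{|k_j|^2} S_{a_j(\eps),b_j(\eps)}\big( \inner{k_j}{x} \big), \]
where $0 \leq r \leq N$, the vectors $k_j \in \Lambda^* \setminus \{0\}$ are pairwise orthogonal, and $a_j,b_j$ are complex valued analytic functions that vanish at $0$.
\end{definition}

For such a potential each $\theta = \inner{k_j}{x}$ satisfies Equation \eqref{std} with potential $S_{a_j,b_j}$. Suris' integral for that equation is
\begin{equation}\label{suris-int}
I(\theta_0,\theta_1) = \re\!\left( a e^{i\theta_0} + e^{i(\theta_1-\theta_0)}\big(1 + ae^{i\theta_0} + be^{2i\theta_0}\big) \right).
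\end{equation}
It is symmetric, and it is even in $\theta_1 - \theta_0 + \frac12 S_{a,b}'(\theta_0) = \frac12(\theta_1 - \theta_{-1})$, so it is conserved. Together with the components of $y-x$ orthogonal to all $k_j$, these integrals show that potentials of Suris type satisfy (B).

\subsection{The effective potential}

Let $\omega$ be rational of order $m$. Denote by $\Pi_\omega$ the average over the translations $t \mapsto t + j\omega$, $0 \leq j < m$, and put $\Delta_\omega u(t) = u(t+\omega) - 2u(t) + u(t-\omega)$. This operator multiplies $e^{i\inner{k}{t}}$ by $-4\sin^2\frac12\inner{k}{\omega}$, so it is invertible on the kernel of $\Pi_\omega$. For small $\eps$ the implicit function theorem, applied to the $m$ values $u(t+j\omega)$, gives a unique small $\Lambda$-periodic solution $u = \O(\eps)$ of
\begin{equation}\label{LS}
\Delta_\omega u = -(1 - \Pi_\omega)\big[ \nabla V(t+u) \big], \qquad \Pi_\omega u = 0.
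\end{equation}
The \emph{effective potential} is
\[ W_\omega(t) = \Pi_\omega\!\left[ V(t+u(t)) - \tfrac12 |u(t+\omega) - u(t)|^2 \right]. \]

\begin{lemma}\label{lemma-W}
\begin{enumerate}[$(a)$]
\item The points $x_j = t + j\omega + u(t+j\omega)$ satisfy
\[ x_{j+1} - 2x_j + x_{j-1} + \nabla V(x_j) = \nabla W_\omega(t). \]
\item The first variation of $W_\omega$ with respect to $V$ is $\Pi_\omega[\delta V(t+u)]$.
\item The coefficient $\widehat W_\omega(n,k)$ vanishes unless $\inner{k}{\omega} \in 2\pi\Z$. In that case it equals $\widehat V(n,k)$ plus a linear combination of products $\prod_i \widehat V(n_i,k_i)$ of at least two factors, with $\sum_i (n_i,k_i) = (n,k)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Equation \eqref{LS} says that the expression defining $W_\omega(t)$ is stationary with respect to the values $u(t+j\omega)$, subject to their sum being zero. Hence we may keep $u$ fixed when we vary $t$ or $V$. This gives $\nabla W_\omega = \Pi_\omega[\nabla V(t+u)]$, which is $(a)$, and it gives $(b)$. Part $(c)$ follows by solving \eqref{LS} order by order.
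\end{proof}

For an open ball $U$ and $k \in \Lambda^*$ let
\[ H_k = \{ \omega \in U \mid \inner{k}{\omega} \in 2\pi\Z \setminus \{0\} \}. \]
This is a finite union of pieces of parallel hyperplanes, in which the rational points are dense. There is a constant $K$ such that $H_k$ is nonempty whenever $|k| \geq K$.

\begin{definition}
The potential $V$ is \emph{formally integrable} if there is a ball $U$ such that, for all $n$ and $k$, the rational $\omega \in H_k$ with $\widehat W_\omega(n,k) = 0$ are dense in $H_k$.
\end{definition}

\begin{lemma}\label{lemma-trig}
If $V$ is formally integrable, then every $(n,k) \in \Sigma$ with $|k| \geq K$ is a sum of at least two elements of $\Sigma$, and every $V_n$ is a trigonometric polynomial.
\end{lemma}
\begin{proof}
The first claim follows from Lemma \ref{lemma-W}$(c)$, applied to a point $\omega \in H_k$ with $\widehat W_\omega(n,k) = 0$. The second follows from the first by induction on $n$.
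\end{proof}

\begin{proposition}\label{prop-formal}
Condition {\normalfont(B)} implies {\normalfont(A)}, and each of {\normalfont(A)} and {\normalfont(C)} implies that $V$ is formally integrable.
\end{proposition}
\begin{proof}
We may assume that $U$ is a ball. Suppose that (A) holds. Write a periodic solution as $x_j = t + j\omega + u_j$, where the $u_j$ have mean zero. Then $u_j = \O(\eps)$, so $u_j = u(t+j\omega)$ and $\nabla W_\omega(t) = 0$. Since $t \mapsto t + u(t)$ is a diffeomorphism for small $\eps$, every $t$ occurs. Hence $W_\omega$ is constant in $t$ for a sequence $\eps \to 0$, and so are its Taylor coefficients.

Now let $\Phi$ be any first integral. At $\eps = 0$ it is invariant under translation by $y-x$, so by continuity it is a function $\Phi_0(y-x)$. For the points $x_j$ of Lemma \ref{lemma-W}$(a)$ we have $\Phi(x_{j-1},x_j) = \Phi(x_j, x_{j+1} - \nabla W_\omega)$. Summing over a period, we find
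\[ 0 = \sum_{j=1}^m \big( \Phi(x_j,x_{j+1}) - \Phi(x_j,x_{j+1} - \nabla W_\omega) \big) = m \big( \Phi_0'(\omega) + \O(\eps) \big) \nabla W_\omega . \]
Under (B) this gives $\nabla W_\omega = 0$ for small $\eps$, hence (A).

Under (C) it shows that the first nonconstant term of the $\eps$-expansion of $W_\omega$ contains only frequencies orthogonal to $\omega$. We use induction on $n$ and assume that $V_1,\ldots,V_{n-1}$ are trigonometric polynomials. The frequencies in the terms of $W_\omega$ of order less than $n$ then lie in a finite set that does not depend on $\omega$. Choose a rational $\omega \in H_k$ such that $\inner{k'}{\omega} \notin 2\pi\Z$ for all $k'$ in this set that are not parallel to $k$. Such points are dense in $H_k$. The terms of order less than $n$ now contain only frequencies parallel to $k$. Since $\inner{k}{\omega} \neq 0$, these terms are constant, and $\widehat W_\omega(n,k) = 0$. As in Lemma \ref{lemma-trig}, it follows that $V_n$ is a trigonometric polynomial.
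\end{proof}

\section{Modified Lagrangians}\label{sec-modlag}

In this section we recall the construction of \cite{vermeeren} in a form that involves only formal power series. Fix a positive integer $m$ and consider a discrete Lagrangian
\[ L(x,y) = \frac{1}{2m}|y-x|^2 + \O(\eps) \]
which is a power series in $y-x$ and $\eps$. Its coefficients are either analytic periodic functions of $x$ or, for $N=1$, Laurent polynomials in $e^x$.

We work with formal series in $\eps,\dot x,\ddot x,\ldots$ with such coefficients. We give $x^{(j)}$ degree $j$ and $\eps$ degree $2$, which corresponds to counting powers of the step size. The total derivative $\D$ raises the degree, so power series in $\D$ are well defined. In particular $T = e^{\D}$ is the shift by one step. Put
\[ \cL_\disc = L(x,Tx), \qquad p = T^{-1} \partial_2 L(x,Tx), \qquad \cE = p + \partial_1 L(x,Tx). \]
Then $\cE = 0$ is the discrete Euler-Lagrange equation. The Euler-Maclaurin formula converts the sum of $\cL_\disc$ into the integral of the \emph{meshed modified Lagrangian}
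\[ \cL_\mesh = \frac{\D}{e^{\D} - 1} \cL_\disc . \]

\begin{proposition}\label{prop-modlag}
\begin{enumerate}[$(a)$]
\item There is a unique series $\Psi(x,v,\eps) = \O(\eps)$ such that $\cE$ vanishes when we substitute $\dot x = v$, the \emph{modified equation} $\ddot x = \Psi$, and its derivatives. After this substitution $\D = v\,\partial_x + \Psi\,\partial_v$, and $e^{\D}$ is the discrete flow of $L$ in the coordinates $(x,v)$, where $y = Tx = x + v + \O(\eps)$.
\item The same substitution turns $\cL_\mesh$ into a series $\cL_\md(x,v,\eps)$ with
\begin{equation}\label{dL}
\d\cL_\md = \inner{\D p}{\d x} + \inner{p}{\d v}.
\end{equation}
Hence the modified equation is the Euler-Lagrange equation of $\cL_\md$, and the energy $E = \inner{p}{v} - \cL_\md = \frac{1}{2m}|v|^2 + \O(\eps)$ satisfies $\D E = 0$.
\item If all constant sequences solve the discrete Euler-Lagrange equation, then $\Psi$ vanishes for $v = 0$.
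\end{enumerate}
\end{proposition}
\begin{proof}
We have $\cE = -\frac1m(T - 2 + T^{-1})x + \O(\eps)$. Therefore $\ddot x + m\cE$ is the sum of a term $\eps f(x)$ and terms of degree at least three. Starting from $\Psi = 0$, substitute $\Psi$ into $\ddot x + m\cE$ to obtain a new $\Psi$. A change of $\Psi$ in degree $j$ or higher affects the result only in degree $j+1$ or higher. So the iteration converges to a unique fixed point. All iterates are $\O(\eps)$, and under the assumption of $(c)$ all of them vanish for $v=0$. Applying $T$ to $\cE = 0$ shows that $x, Tx, T^2x$ solve the difference equation. This proves $(a)$ and $(c)$.

For $(b)$, let $\D$ act on one-forms as a Lie derivative. Because $\cE = 0$, we have
\[ \d\cL_\disc = \inner{\partial_1 L}{\d x} + \inner{\partial_2 L}{\d (Tx)} = (T-1)\inner{p}{\d x}. \]
Applying $\D/(e^{\D}-1)$ gives $\d\cL_\md = \D\inner{p}{\d x}$, which is \eqref{dL}. It follows that $\d E = \inner{v}{\d p} - \inner{\D p}{\d x}$, hence $\D E = 0$.
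\end{proof}

We can now add a fourth condition on $V$.
\begin{enumerate}[(A)]
\setcounter{enumi}{3}
\item For the Lagrangian \eqref{Ldisc}, the series $\Psi$ converges, uniformly in $x$, to an analytic function for small $v$ and $\eps$.
\end{enumerate}

\begin{proposition}\label{prop-conv}
Condition {\normalfont(D)} implies {\normalfont(C)}, and potentials of Suris type satisfy {\normalfont(D)}.
\end{proposition}
\begin{proof}
If $\Psi$ converges, then so do $T^{\pm1}x$ and $p = x - T^{-1}x$, and hence $\d E$. After subtracting a series in $\eps$ alone, $E$ converges and is an integral as in (C).

For the second claim it suffices, by uniqueness of $\Psi$, to consider $N=1$ and $V = S_{a(\eps),b(\eps)}$. We use the coordinates $\theta = \theta_0$ and $\eta = \frac12(\theta_1 - \theta_{-1})$. Then $F$ preserves $\d\theta \wedge \d\eta$, and the reflection $\eta \mapsto -\eta$ reverses $F$ and hence $\D$. The integral \eqref{suris-int} reads $I = \re(ae^{i\theta}) + \rho\cos\eta$, where $\rho = |1 + ae^{i\theta} + be^{2i\theta}|$. Let $\Xi$ be the Hamiltonian vector field of $-I$, so that $\Xi\theta = \rho\sin\eta$.

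Since $\D\theta$ is odd in $\eta$, the quotient $\tau = \D\theta/\Xi\theta$ is a power series in $\eta$ and $\eps$, with constant term $1$. The operator $e^{\D} - 1$ is $\D$ times an invertible operator, so $\D$ annihilates every $F$-invariant series. In particular $\D I = 0 = \Xi I$, which gives $\D = \tau\Xi$. Both vector fields are $F$-invariant, hence so is $\tau$, and $\Xi\tau = 0$. Thus $F$ is the time-$\tau$ flow of $\Xi$.

Let $\Theta(t)$ be the $\theta$-component of the time-$t$ flow of $\Xi$. Then $\Theta(t) - \Theta(-t)$ is odd in $\eta$, so it equals $2\eta\, G(t,\theta,\eta,\eps)$ with $G$ analytic and $G(t,\theta,0,0) = t$. The definition of $\eta$ now says that $G(\tau,\theta,\eta,\eps) = 1$. By the implicit function theorem $\tau$ converges, hence so do $v = \D\theta$ and $\Psi = \D v$.
\end{proof}

\section{One degree of freedom}\label{sec-one}

Let $N=1$ and $\Lambda = 2\pi\Z$. We put $X = e^{ix}$, $Y = e^{iy}$ and $\varphi = -iV'$, and we write $\partial$ for the operator $X \frac{\d}{\d X}$, or $z\frac{\d}{\d z}$ on functions of $z$. Then $\varphi = \partial V$, and Equation \eqref{std} becomes
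\[ X_{j+1}X_{j-1} = R(X_j), \qquad R(X) = X^2 e^{\varphi(X)}. \]
Let $\cA = \C[X^{\pm1}][[\eps]]$. By a \emph{force} we mean any $\varphi = \sum_{k \neq 0} c_k X^k \in \eps\cA$. Its coefficients $c_k \in \eps\C[[\eps]]$ need not converge or satisfy a reality condition.

With $z = e^{it}$ and $\zeta = e^{i\omega}$, and with $iu$ renamed $u$, Equation \eqref{LS} reads
\[ u(\zeta z) - 2u(z) + u(z/\zeta) = \varphi\big(ze^{u(z)}\big) - w_\zeta(z), \]
where $w_\zeta = \partial W_\omega$. This makes sense for any force. The series $w_\zeta$ contains only powers $z^k$ with $\zeta^k = 1$ and $k \neq 0$, and $u$ contains only powers with $\zeta^k \neq 1$. We call the root of unity $\zeta$ a \emph{resonance} of $\varphi$ if $w_\zeta \neq 0$. A formally integrable potential gives a force without resonances in some arc of the unit circle.

For $\zeta^k = 1$, the coefficient $w_{\zeta,k}$ of $z^k$ in $w_\zeta$ is $c_k$ plus a sum of monomials in the $c_j$ of degree at least two. All of them have \emph{frequency} $k$, meaning that their indices add up to $k$. Their coefficients are values at $\zeta$ of rational functions over $\Q$ that depend only on the order of $\zeta$. So an automorphism $\sigma$ of $\C$, acting on coefficients, maps the resonances of $\varphi$ to those of $\sigma\varphi$.

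\subsection{Finiteness of the set of resonances}

Fix an integer $K \geq 2$. We call a set of roots of unity \emph{full} if it contains a solution of $\zeta^k = 1$ for every $k \geq K$.

\begin{lemma}\label{lemma-noether}
For every full set $Z$ there is a number $M$ with the following property. Let $Z' \subset Z$ be full and contain all elements of $Z$ of order at most $M$. Then a force without resonances in $Z'$ has no resonances in $Z$.
\end{lemma}
\begin{proof}
Let $A$ be the ring of formal power series in the variables $c_k$ with $0 < |k| < K$, and let $\fm$ be its maximal ideal. Choose $\zeta_k \in Z$ with $\zeta_k^k = 1$ for every $|k| \geq K$. The equations
\begin{equation}\label{elim}
w_{\zeta_k,k} = 0, \qquad |k| \geq K,
\end{equation}
can be solved by successive approximation for the remaining coefficients $c_k \in \fm$. All monomials of $c_k$ have frequency $k$, hence degree at least $|k|/K$, so all sums converge. The solution is unique, also over any quotient of $A$ and over $\C[[\eps]]$, because two solutions that agree modulo some power of the maximal ideal agree modulo the next.

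Substitute this solution into all $w_{\zeta,k}$ with $\zeta \in Z$, and let $J \subset A$ be the ideal they generate. It does not depend on the choice of the $\zeta_k$. Indeed, modulo $J$ our solution also satisfies the equations \eqref{elim} for any other choice. So it agrees with the other solution modulo $J$, and the other ideal is contained in $J$. By symmetry they are equal.

By the Artin-Rees lemma \cite[Theorem 8.5]{matsumura} there is an $r$ with $J \cap \fm^r \subset \fm J$. Put $M = rK$. Given $Z'$, choose all $\zeta_k$ in $Z'$, and let $J' \subset J$ be generated by the $w_{\zeta,k}$ with $\zeta \in Z'$. For $\zeta \in Z \setminus Z'$ only frequencies $|k| > M$ occur, so $w_{\zeta,k} \in \fm^r$. Hence $J = J' + \fm J$, and Nakayama's lemma gives $J = J'$.

A force without resonances in $Z'$ satisfies \eqref{elim}. So it is the image of our solution under a homomorphism $A \to \C[[\eps]]$ that annihilates $J' = J$.
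\end{proof}

\begin{proposition}\label{prop-finite}
A force without resonances in some arc has only finitely many resonances.
\end{proposition}
\begin{proof}
Let $Z$ be the set of roots of unity in the arc. We may assume that the arc is open, has length $2\pi\gamma$, and does not contain $1$. Fix an integer $d > 1/\gamma$, so that $Z$ contains a $k$-th root of unity for every $k \geq d$. Apply Lemma \ref{lemma-noether} with $K = d^2$, and take $M \geq d$. Let $\overline Z \supset Z$ be the set of roots of unity that are not a resonance of any force without resonances in $Z$. We will show that $\overline Z$ contains all roots of large order.

Let $\sigma$ be an automorphism of $\C$ that fixes all roots of order at most $M$, and suppose that $Z' = Z \cap \sigma^{-1}Z$ is full. If $\varphi$ has no resonances in $Z$, then $\sigma^{-1}\varphi$ has none in $Z'$. By Lemma \ref{lemma-noether} it has none in $\overline Z$, so $\varphi$ has none in $\sigma\overline Z$. Since $\sigma$ permutes the finitely many roots of each order, this shows that $\sigma\overline Z = \overline Z$.

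For a prime $\ell$ and an $\ell$-adic unit $a$, choose an automorphism $\sigma_{\ell,a}$ that raises the roots of $\ell$-power order to the power $a$ and fixes the roots of order prime to $\ell$. Let $\ell^e$ be the least power of $\ell$ that is at least $d$. Every $k \geq d^2$ is divisible either by $\ell^e$ or by a number $k' \geq d$ prime to $\ell$. Hence $Z'$ is full as soon as it contains an $\ell^e$-th root of unity. It follows that $\sigma_{\ell,a}$ preserves $\overline Z$ in each of the following cases:
\begin{enumerate}[$(i)$]
\item $a \equiv 1$ modulo a power of $\ell$ that is at least $M$;
\item $\ell > M$ and $aj \equiv j'$ modulo $\ell$, for some $j,j'$ with $e^{2\pi i j/\ell}, e^{2\pi i j'/\ell} \in Z$.
\end{enumerate}
For large $\ell$, the units in $(ii)$ generate all $\ell$-adic units. Otherwise a nontrivial character modulo $\ell$ would be constant on at least $\gamma\ell - 1$ consecutive integers. This contradicts the P\'olya-Vinogradov inequality \cite[Chapter 23]{davenport}, which bounds its sum over any interval by $\sqrt\ell\log\ell$.

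We use $(i)$ for the finitely many remaining primes. This gives an integer $M'$ with the following property: if $j,j'$ are prime to $n$ and congruent modulo $\gcd(M',n)$, then $e^{2\pi i j/n} \in \overline Z$ if and only if $e^{2\pi i j'/n} \in \overline Z$. Given $j$ and $n$, inclusion-exclusion shows that the number of such $j'$ in an interval of length $\gamma n$ is at least
\[ \frac{\gamma n}{M'} \prod_{\ell \mid n}\Big(1 - \frac1\ell\Big) - 2^{\nu(n)}, \]
where $\nu(n)$ is the number of primes dividing $n$. This is positive for large $n$. We can then take $e^{2\pi i j'/n} \in Z$, so $e^{2\pi i j/n} \in \overline Z$.
\end{proof}

\subsection{The slope of the invariant curves}

Next we replace $\zeta$ by an indeterminate $q$. Let $\cR$ be the ring of rational functions whose poles on the Riemann sphere are all roots of unity. The \emph{Lindstedt series} is the unique $u(z,q) \in \eps\cR[z^{\pm1}][[\eps]]$ without $z^0$-term such that
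\begin{equation}\label{lindstedt}
u(qz,q) - 2u(z,q) + u(z/q,q) = \varphi\big(ze^{u(z,q)}\big).
\end{equation}
To see that it exists, solve order by order while allowing an extra constant on the right hand side. Multiplying by $1 + \partial u$ and comparing $z^0$-terms shows that this constant is zero. The coefficient of $z^k$ is obtained by dividing an element of $\cR$ by $q^k - 2 + q^{-k}$. Therefore $u(qz,q)$ also has coefficients in $\cR$. By uniqueness, $u(z,1/q) = u(z,q)$.

Write $r = Y/X$ and $\cB = \C(r)[X^{\pm1}][[\eps]]$. We regard the elements of $\cB$ as functions of $X$ and $Y$. The formulas
\[ X = ze^{u(z,q)}, \qquad r = q\, e^{u(qz,q) - u(z,q)} \]
define a formal change of coordinates that is the identity modulo $\eps$. It preserves the property of having coefficients in $\cR$, because $q\frac{\d}{\d q}$ maps $\cR$ to itself. In the new coordinates $F$ is $(z,q) \mapsto (qz,q)$. The invariant curves $q = \mathrm{const}$ have the \emph{slope}
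\[ s(X,Y) = \frac{\d\log Y}{\d\log X} = \frac{1 + (\partial u)(qz,q)}{1 + (\partial u)(z,q)} \ \in\ 1 + \eps\cR[X^{\pm1}][[\eps]] \subset \cB . \]

\begin{lemma}\label{lemma-sym}
The slope satisfies
\begin{align}
s(X,Y)\, s(Y,X) &= 1, \label{swap} \\
s(X,Y) + s\big(X,R(X)/Y\big) &= 2 + \partial\varphi(X). \label{reflect}
\end{align}
\end{lemma}
\begin{proof}
The involution $(X,Y) \mapsto (Y,X)$ corresponds to $(z,q) \mapsto (qz,1/q)$, which gives \eqref{swap}. The involution $(X,Y) \mapsto (X,R(X)/Y)$ corresponds to $(z,q) \mapsto (z,1/q)$, so \eqref{reflect} follows by applying $\partial$ to \eqref{lindstedt}.
\end{proof}

\subsection{The modified Lagrangian of a resonance}

The coefficients of $s$ may have poles of arbitrarily high order at a root of unity. The next lemma shows that they all come from expanding a single simple pole whose position depends on $X$ and $\eps$.

\begin{lemma}\label{lemma-pole}
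For every root of unity $\zeta$ there is an $r_\zeta \in \zeta + \eps\cA$ such that the coefficients of $(r - r_\zeta)s$ have no pole at $r = \zeta$. If $\zeta$ is not a resonance, then the coefficients of $s$ itself have no pole there.
\end{lemma}
\begin{proof}
Let $m$ be the order of $\zeta$ and write $X_j = \zeta^j e^{\xi_j}$. The difference equation is the Euler-Lagrange equation of the action
\[ \sum_j \left( \tfrac12(\xi_{j+1} - \xi_j)^2 + V\big(\zeta^j e^{\xi_j}\big) \right), \]
where $V = \partial^{-1}\varphi$ is considered as a function of $X$. For given $\xi_0$ and $\xi_m$, the sum over $0 \leq j < m$ has a unique formal stationary point in $\xi_1,\ldots,\xi_{m-1}$. Its stationary value
\[ L_\zeta(\xi_0,\xi_m) = \frac{1}{2m}(\xi_m - \xi_0)^2 + \O(\eps) \]
is a discrete Lagrangian as in Section \ref{sec-modlag}, and its flow is $F^m$. Let $\D$, $\Psi$ and $E$ be given by Proposition \ref{prop-modlag}, in the variables $\xi = \xi_0$ and $v$. We have $r = \zeta e^\delta$, where
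\[ \delta = \xi_1 - \xi_0 = \delta(\xi,v) = \frac{v}{m} + \O(\eps). \]
So $\delta$ can replace $v$ as a coordinate, and $E = \frac{m}{2}\delta^2 + \O(\eps)$ lies in $\C[X^{\pm1}][[\delta,\eps]]$.

We compare $E$ with the Lindstedt series in the ring $\C[X^{\pm1}]((\delta))[[\eps]]$, which contains $\cB$. In the coordinates $(z,q)$, the map $F^m$ multiplies the coefficient of $z^k$ by $q^{km}$. Since $E$ is invariant under $F^m$, it does not depend on $z$. Thus $E$ is annihilated both by $\D$ and by differentiation along the curves $q = \mathrm{const}$. Because $\partial E/\partial\delta = m\delta + \O(\eps)$ is invertible in our ring, these two vector fields have the same slope:
\[ s = 1 + \frac{\D\delta}{\D\xi} = 1 + \frac{\partial\delta}{\partial\xi} + \frac{\Psi}{v}\,\frac{\partial\delta}{\partial v}. \]
Put $r_\zeta = \zeta e^{\delta(\xi,0)}$. Then $r - r_\zeta$ is $v$ times a unit of $\C[X^{\pm1}][[\delta,\eps]]$, which proves the first claim.

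If $w_\zeta = 0$, then $\xi_j = \log z + u(\zeta^j z)$ is a formal $m$-periodic solution, and $\xi_0$ is an invertible function of $\log z$. So all constant sequences solve the Euler-Lagrange equation of $L_\zeta$. By Proposition \ref{prop-modlag}$(c)$ the series $\Psi$ is divisible by $v$, which proves the second claim.
\end{proof}

\subsection{Forces with finitely many resonances}

Let $\K = \C((\eps))$ and $\K_X = \C(X)((\eps))$.

\begin{lemma}\label{lemma-rational}
If $\varphi$ has finitely many resonances, then $s \in \K(X,Y)$. As a function of $Y$, it has no pole at $0$ or at $\infty$.
\end{lemma}
\begin{proof}
Let $n$ be the number of resonances and let $B = \prod_\zeta (Y - Xr_\zeta)$ be the product over them. By Lemma \ref{lemma-pole}, the coefficients of $Bs$ are rational functions of $r$ without finite poles. They grow at most like $r^n$, so they are polynomials of degree at most $n$. Hence $s = A/B$ with $A,B \in \cA[Y]$, where $\deg A \leq \deg B = n$ and $B|_{Y=0} \neq 0$. This proves the second claim.

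For $c \in \C \setminus \{0\}$ we can substitute $Y = c$ or $X = c$ in any element of $\cB$, and $B$ remains nonzero. By \eqref{swap},
\[ s(X,c) = \frac{1}{s(c,X)} = \frac{B(c,X)}{A(c,X)} \in \K(X). \]
Take $2n+1$ distinct values of $c$. The linear equations $\widetilde A(c) = s(X,c)\widetilde B(c)$ have a nontrivial solution in polynomials $\widetilde A, \widetilde B \in \K(X)[Y]$ of degree at most $n$, and necessarily $\widetilde B \neq 0$. The polynomial $\widetilde A B - A\widetilde B \in \K_X[Y]$ has degree at most $2n$ and has $2n+1$ zeros. Therefore $s = \widetilde A/\widetilde B$.
\end{proof}

\begin{proposition}\label{prop-suris}
If a force has no resonances in some arc, then there are a positive integer $k$ and $a,b,a',b' \in \eps\C[[\eps]]$ such that
\begin{equation}\label{suris-force}
k\varphi = \log\!\big(1 + a'X^{-k} + b'X^{-2k}\big) - \log\!\big(1 + aX^k + bX^{2k}\big).
\end{equation}
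\end{proposition}
\begin{proof}
By Proposition \ref{prop-finite} and Lemma \ref{lemma-rational} we can write $s = P/Q$ with coprime $P,Q \in \K[X,Y]$, where
\[ Q = Q_n(X)Y^n + \ldots + Q_0(X), \qquad Q_0Q_n \neq 0, \qquad \deg_Y P \leq n. \]
By \eqref{swap}, $P(X,Y)$ is a constant multiple of $Q(Y,X)$. Hence $\deg_X Q \leq n$. If $n = 0$, then $s = 1$ and $\varphi = 0$ by \eqref{reflect}. So assume that $n \geq 1$.

Equation \eqref{reflect} is an identity in $\K_X(Y)$. It shows that $Y \mapsto R/Y$ permutes the $n$ poles of $s$, counted with multiplicity in an algebraic closure of $\K_X$. Their product is $\pm Q_0/Q_n$, so
\begin{equation}\label{power}
R^n = (Q_0/Q_n)^2 .
\end{equation}
Letting $Y \to \infty$ in \eqref{reflect} we also find $2 + \partial\varphi = s(X,\infty) + s(X,0) \in \K(X)$.

Let $G$ be the group of roots of unity $\nu$ with $s(X,\nu Y) = s(X,Y)$. It is finite because $n \geq 1$, say of order $k$. By \eqref{swap} we also have $s(\nu X,Y) = s(X,Y)$ for $\nu \in G$. Therefore $\partial\varphi$, and hence $\varphi$, contains only powers of $X^k$.

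By \eqref{power}, every conjugate of $R$ over $\K(X)$ has the form $\nu R$ with $\nu^n = 1$. Apart from $R$, Equation \eqref{reflect} involves only coefficients in $\K(X)$, so it also holds for $\nu R$. Hence $s(X,\nu R/Y) = s(X,R/Y)$, which means that $\nu \in G$. It follows that $R^k \in \K(X)$. Since $R^k = X^{2k}e^{k\varphi}$ is invariant under $X \mapsto \nu X$ for $\nu \in G$, we have $R^k = \rho(X^k)$ for a rational function $\rho$ over $\K$. Comparing degrees in the $k$-th power of \eqref{power} gives $nk\deg\rho \leq 2kn$, so $\deg\rho \leq 2$.

Write $\rho$ as a quotient of polynomials of degree at most two over $\C[[\eps]]$, not both divisible by $\eps$. Modulo $\eps$, the numerator is the denominator times the square of the variable, so the denominator is a nonzero constant. This gives \eqref{suris-force} up to an additive constant. That constant is zero because $\varphi$ has no $X^0$-term.
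\end{proof}

Suppose that $\varphi = -iV'$ comes from a real analytic potential. Then it is imaginary on the unit circle, so $a' = \bar a$ and $b' = \bar b$. Furthermore $a = -kc_k$ and $b = \frac12a^2 - kc_{2k}$ converge. In this case \eqref{suris-force} says that $V = k^{-2}S_{a,b}(kx)$.

\section{Several degrees of freedom}\label{sec-many}

We return to arbitrary $N$ and to the notation of Section \ref{sec-std}.

\begin{lemma}\label{lemma-split}
If $V \neq 0$ is formally integrable, then it has a frequency $\alpha$ such that every frequency of $V$ is parallel or orthogonal to $\alpha$.
\end{lemma}
\begin{proof}
By Lemma \ref{lemma-trig}, every element of $\Sigma$ is a sum of elements with $|k| < K$. Hence $|k|/n$ attains a maximum on $\Sigma$. Choose a maximizer $(n_*,\alpha)$ that is the smallest element of $\Sigma$ on its ray. The additive \emph{weight}
\[ \mu(n,k) = n - n_*\frac{\inner{\alpha}{k}}{|\alpha|^2} \]
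is nonnegative on $\Sigma$, by the Cauchy-Schwarz inequality. It vanishes only at points $c(n_*,\alpha)$ with $c \geq 1$.

Call a frequency \emph{mixed} if it is neither parallel nor orthogonal to $\alpha$. Let $V_\parallel$ and $V_\perp$ be the parts of $V$ with parallel and with orthogonal frequencies. Equation \eqref{LS} for $V_\parallel + V_\perp$ decouples, so
\begin{equation}\label{W-split}
W_\omega[V_\parallel + V_\perp] = W_\omega[V_\parallel] + W_\omega[V_\perp],
\end{equation}
which has no mixed frequencies. Therefore, if $k$ is mixed, the products in Lemma \ref{lemma-W}$(c)$ that have no mixed factor add up to zero.

Suppose that $\Sigma$ has mixed elements. By the last observation and formal integrability, a mixed element with $|k| \geq K$ is a sum of at least two elements of $\Sigma$, one of which is mixed. That one has smaller $n$ and no greater weight. By induction, the infimum of $\mu$ over the mixed elements equals the infimum over those with $|k| < K$. So it is attained, with a value $\mu_0 > 0$. Among the mixed elements of weight $\mu_0$ choose $(n_1,\beta)$ with $n_1$ minimal. Since $V$ is real, $(n_1,-\beta)$ also lies in $\Sigma$, and its weight is at least $\mu_0$. Hence
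\[ \gamma = \frac{\inner{\alpha}{\beta}}{|\alpha|^2} > 0 . \]

For a positive integer $j$, put $(n,k) = (n_1,\beta) + j(n_*,\alpha)$. This pair is mixed and has weight $\mu_0$. We compute $\widehat W_\omega(n,k)$ for rational $\omega \in H_k$. A product that contributes has exactly one mixed factor, of weight $\mu_0$, and all its other factors have weight zero. Write $y^c = \eps^{cn_*}e^{ic\inner{\alpha}{t}}$, where $c$ is rational with bounded denominator. By Lemma \ref{lemma-W}$(b)$, the number $\widehat W_\omega(n,k)$ is the coefficient of $y^j$ in
\begin{equation}\label{first-var}
\sum_{c \geq 0} \widehat V(n_1 + cn_*, \beta + c\alpha)\, y^c e^{(\gamma+c)\theta}.
\end{equation}
Here $\theta$ is the weight zero part of $i\inner{\alpha}{u}$. Let $\kappa = \inner{\alpha}{\omega}$ and $v_c = \widehat V(cn_*,c\alpha)$. If $\kappa$ avoids a discrete set, the projection in \eqref{LS} plays no role up to order $y^j$, and to this order
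\[ \Delta_\omega\theta = |\alpha|^2 \sum_{c \geq 1} c\, v_c\, y^c e^{c\theta}, \qquad \Delta_\omega y^c = -4\sin^2\!\left(\tfrac{c\kappa}{2}\right) y^c . \]
Hence $\widehat W_\omega(n,k) = f_j(\kappa)$, where $f_j$ is a meromorphic function.

Each factor $v_c$ comes with one divisor that vanishes to second order at $\kappa = 0$. So $f_j$ has a pole of order at most $2j$ there, and the leading coefficient involves only $v_1$ and the term $c=0$ of \eqref{first-var}. To find it we may replace the equation for $\theta$ by $-\kappa^2(y\partial_y)^2\theta = |\alpha|^2v_1ye^\theta$. Its solution is $\theta = -2\log\big(1 + |\alpha|^2v_1y/(2\kappa^2)\big)$. Therefore
\[ \lim_{\kappa \to 0} \kappa^{2j}f_j(\kappa) = \widehat V(n_1,\beta)\binom{-2\gamma}{j}\left(\frac{|\alpha|^2v_1}{2}\right)^{\!j} \neq 0, \]
because $\gamma > 0$. So the zeros of $f_j$ are isolated.

For large $j$ the set $H_k$ is nonempty, and $\kappa$ is not constant on it since $k$ is not parallel to $\alpha$. Hence $\widehat W_\omega(n,k) \neq 0$ at all rational points of a nonempty open subset of $H_k$. This contradicts formal integrability.
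\end{proof}

All ingredients of the classification are now in place.

\begin{theorem}\label{thm-main}
Let $V$ be a real analytic function on $(\R^N/\Lambda) \times (-\eps_0,\eps_0)$, of mean zero in $x$, with $V(x,0) = 0$. Each of the conditions {\normalfont(A)}, {\normalfont(B)}, {\normalfont(C)} and {\normalfont(D)} holds if and only if $V$ is of Suris type.
\end{theorem}
\begin{proof}
Potentials of Suris type satisfy (B) and (D). By Propositions \ref{prop-formal} and \ref{prop-conv} they also satisfy (A) and (C), and each of the four conditions implies formal integrability. It remains to show that a formally integrable $V$ is of Suris type. We use induction on the dimension of the span of its frequencies. If that is zero, then $V = 0$.

Otherwise Lemma \ref{lemma-split} gives $V = V_\parallel + V_\perp$. The two terms in \eqref{W-split} have no nonzero frequency in common, so both parts are formally integrable. The induction hypothesis applies to $V_\perp$.

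Let $\alpha_0 \in \Lambda^*$ be a primitive vector parallel to $\alpha$. The variable $\theta = \inner{\alpha_0}{x}$ satisfies Equation \eqref{std} with the $2\pi$-periodic potential $|\alpha_0|^2V_\parallel$. Its effective potential at $\kappa = \inner{\alpha_0}{\omega}$ is $|\alpha_0|^2W_\omega[V_\parallel]$. If $\kappa$ lies in the interval $\inner{\alpha_0}{U}$ and $j\kappa \in 2\pi\Z \setminus \{0\}$, then the points $\omega \in U$ with $\inner{\alpha_0}{\omega} = \kappa$ form a nonempty open subset of $H_{j\alpha_0}$. So all Fourier coefficients of nonzero frequency of this effective potential vanish. By Lemma \ref{lemma-trig} we obtain a force, and it has no resonances in some arc. Proposition \ref{prop-suris} and the observation following it give
\[ V_\parallel = \frac{1}{|k\alpha_0|^2}S_{a(\eps),b(\eps)}\big(\inner{k\alpha_0}{x}\big). \qedhere \]
\end{proof}

In particular, Suris' theorem holds for periodic potentials without any ansatz for the dependence of the integral on $\eps$.

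\begin{corollary}
Let $N=1$. If the standard map has an analytic first integral on some interval which is not a function of $\eps$ alone, then $V = k^{-2}S_{a(\eps),b(\eps)}(kx)$ for small $\eps$.
\end{corollary}
\begin{proof}
Subtract a polynomial in $\eps$ and divide by a power of $\eps$ to make the integral nonconstant at $\eps = 0$. It then satisfies (B) on a subinterval.
\end{proof}

\section{Examples}\label{sec-ex}

\begin{example}[The slope of a Suris map]
For $V = S_{a,b}$, differentiating the integral \eqref{suris-int} gives
\[ s(X,Y) = \frac{Y^2 + \bar aY + \bar b - X^2(1 + aY + bY^2)}{Y^2(1 + aX + bX^2) - (X^2 + \bar aX + \bar b)} . \]
The denominator vanishes at $Y = \pm\sqrt{R(X)}$. These are the poles of Lemma \ref{lemma-pole} for $\zeta = \pm1$, and Equation \eqref{power} holds with $n=2$.

For $V = k^{-2}S_{a,b}(kx) \neq 0$, all $k$-th roots of unity are resonances, by Lemma \ref{lemma-W}$(c)$. If $k \geq 3$, one of them has its rotation number in $[\frac16,\frac13]$. So these integrable families violate the hypothesis of \cite{ft}, whereas Theorem \ref{thm-main} covers them.
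\end{example}

\begin{example}[Discretizations with a conserved energy]
Let $V_1$ be a periodic potential of mean zero. We ask whether the St\"ormer-Verlet method for $\ddot x = -\nabla V_1(x)$ can be given an exactly conserved modified energy, in the sense of (C), by using an analytic potential $V = h^2V_1 + \O(h^4)$ with $\eps = h^2$. To first order in $a$ and $b$ we have $S_{a,b}(\theta) = -\re(2ae^{i\theta} + be^{2i\theta})$. By Theorem \ref{thm-main} this is possible if and only if
\[ V_1(x) = \sum_j \re\!\left( A_je^{i\inner{k_j}{x}} + B_je^{2i\inner{k_j}{x}} \right) \]
with pairwise orthogonal $k_j$. It is possible for $\cos x + \cos 2x$. It is impossible for $\cos x + \cos 3x$, although the differential equation is integrable, and for the Froeschl\'e potential $\cos x_1 + \cos x_2 + \cos(x_1+x_2)$. In the last two cases the modified equation fails to converge for every choice of the correction terms.
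\end{example}

\section{Conclusion and outlook}

We asked which analytic families of periodic potentials, starting at zero, give integrable standard maps. The answer is the same for all the notions of integrability we considered: only Suris' potentials and their orthogonal sums do. The analysis of the resonances reduces the question to one about a single rational function.

Our argument is perturbative and depends on periodicity. It does not decide whether an individual large potential with an annulus of invariant curves must be a Suris potential. Nor does it remove the ansatz from the nonperiodic part of Suris' theorem, which contains the McMillan map. Both problems seem to require a way to continue the slope analytically in place of its expansion in $\eps$.

\end{document}
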